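\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[breaklinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\area}{\operatorname{area}}
\numberwithin{equation}{section}

\begin{document}
\title[Ultraviolet stability in the 't Hooft limit]{Ultraviolet stability of three-dimensional lattice gauge theory in the 't Hooft limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Wilson's lattice gauge theory on $\zz^3$ at weak 't Hooft coupling $1/\beta$, with any closed subgroup of $U(N)$ as gauge group. Along a sequence of scales $L$ running from $1$ to a constant multiple of $\beta$, block averaged plaquettes are shown to be within $C(L/\beta)^{1/2}$ of the identity in normalized Schatten norms. The constants do not depend on $N$, on the group or on $\beta$. The estimate therefore survives when the large $N$ limit and the continuum limit are taken together. It also shows that the string tension in an area law for all loops is at most $C/\beta^2$, the order predicted in physics. Matching lower bounds are not proved.
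\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Wilson \cite{wilson} proposed lattice gauge theory as a regularization of quantum Yang--Mills theory. In the same year 't Hooft \cite{thooft} argued that gauge theories simplify when the order $N$ of the matrices tends to infinity and the coupling is scaled with $N$. The limit of the normalized Wilson loop expectations is called the master field. For physics, one wants to understand it as the lattice spacing goes to zero, which means at large inverse coupling $\beta$.

The master field of the plane is known in the continuum \cite{levy}. In higher dimensions the rigorous theory mostly concerns small $\beta$. There Chatterjee \cite{chatterjee}, Chatterjee and Jafarov \cite{cj} and Jafarov \cite{jafarov} obtained the limit and its $1/N$ corrections for $SO(N)$ and $SU(N)$ as sums over string trajectories. A mass gap and an area law hold in an interval of couplings that does not shrink with $N$ \cite{szz, cns}, and the heat kernel action is treated in \cite{lemoine}. None of these arguments reaches the continuum regime.

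The first requirement for a continuum limit is ultraviolet stability. The field, averaged over a region of fixed physical size, must stay under control as the lattice is refined. In three dimensions the lattice spacing is proportional to $1/\beta$, so the averages have to be followed up to about $\beta$ lattice spacings. For a fixed gauge group, Ba\l aban \cite{balaban2} proved stability bounds for the effective densities on a torus. His constants depend on the group, and his theorem gives no information about the 't Hooft limit.

This paper proves ultraviolet stability in three dimensions with constants that are independent of $N$. The estimate is stated for observables, in infinite volume. The observables are finite linear combinations of ordinary Wilson loops, so the estimate applies directly to every limit point as $N\to\infty$. It bounds the curvature from above. We do not prove that the limiting curvature is nonzero, that the limit is unique, or that the theory confines.

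The proof never computes an effective action. It uses two consequences of reflection positivity. The first says that an observable which is odd under a reflection, summed along $n$ steps in the direction of that reflection, has size $\sqrt n$. The second is a Gaussian bound for the electric field tested against functions that depend on the field itself. It controls how averages taken inside a plane change when the plane is moved. Each coordinate direction can serve as the normal, and the three resulting families of averages agree up to a gauge transformation and a quadratic error. In three dimensions the first inequality is exactly what is needed to sum these errors over all scales.

Sections \ref{blocks} and \ref{gauge} contain the definitions, and Section \ref{results} the results and further references. Section \ref{prelim} collects elementary facts about block averages. The two inequalities are proved in Sections \ref{odd} and \ref{gd}. Sections \ref{planar}--\ref{exchange} treat the planar averages, and the last three sections finish the proofs.

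\section{Block averages on the lattice}\label{blocks}

For an $N\times N$ matrix $X$ let $\sk X=(X-X^*)/2$. We call $X$ a contraction if its operator norm is at most $1$. The polynomial
\[
\chi(X)=\tfrac12(3X-XX^*X)
\]
replaces each singular value $s$ by $(3s-s^3)/2$, so it maps contractions to contractions.

Let $d\in\{2,3\}$. Distances are measured in the $\ell^\infty$ norm. A \emph{field} on $L\zz^d$ assigns a matrix $X(e)$ to each directed edge, with $X(e^{-1})=X(e)^*$. It is a \emph{contraction field} if all $X(e)$ are contractions. For a path $\pi=e_1\cdots e_n$ put $X(\pi)=X(e_1)\cdots X(e_n)$. The endpoints of an edge $e$ are always written $y,y'$. A \emph{gauge transformation} $h$ assigns a unitary matrix to each vertex, and $X^h(e)=h(y)X(e)h(y')^*$. The \emph{defects} of $X$ are the matrices
\[
X(e)X(e)^*-1\qquad\text{and}\qquad X(\pi)-X(\pi'),
\]
where $\pi,\pi'$ are the two paths of length two between opposite corners of a plaquette. We call them unitarity defects and plaquette defects.

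Let $K\ge3$ be odd. A \emph{connector} at $y\in KL\zz^d$ is a random path $\gamma$ in $L\zz^d$ from $y$ to $y+x$, where $x$ is uniform among the points of $L\zz^d$ with $|x|_\infty\le(K-1)L/2$. If $d=3$, it moves straight along each of the three axes in turn, in a uniformly chosen order. If $d=2$, it is uniform among the shortest paths to $y+x$. Averages over these choices are denoted by $\avg$.

Given an edge $e$ of $KL\zz^d$, let $\pi$ be the path that follows $\gamma$, then takes $K$ straight steps to $y'+x$, and then follows the translate of $\gamma$ backwards to $y'$. The \emph{block average} of $X$ is the field
\[
RX(e)=\chi(\avg X(\pi))
\]
on $KL\zz^d$. The map $R$ preserves contraction fields. It commutes with gauge transformations and with the symmetries of $KL\zz^d$. The matrix $RX(e)$ is a real linear combination of products along paths from $y$ to $y'$ that stay within distance $(K-1)L/2$ of $e$. This is a polynomial variant of the averaging operations in \cite{balaban1}.

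The scales depend on $\beta$ and on two absolute constants, a small $\kappa>0$ and a large $u_*$, which are fixed in Section \ref{prelim}. For $\beta\ge e^{u_*}$ let $L_0=1$ and
\[
u_k=\log(\beta/L_k),\qquad g_k=(L_k/\beta)^{1/2},\qquad L_{k+1}=K_kL_k,
\]
where $K_k$ is the least odd integer not smaller than $e^{\kappa u_k}$. We stop at the last index $k_*$ with $u_{k_*}\ge u_*$. Then $u_{k_*}\le2u_*$, so
\begin{equation}\label{top}
e^{-2u_*}\beta\le L_{k_*}\le e^{-u_*}\beta .
\end{equation}
On the lattice $L_k\zz^d$, the symbol $R$ always means block averaging with factor $K_k$.

\section{Gauge theory on a lattice}\label{gauge}

Let $G$ be a closed subgroup of $U(N)$. A configuration $U$ is a field with values in $G$. On a three-dimensional discrete torus of even side, Wilson's measure has density proportional to
\[
\exp\Bigl(N\beta\sum_{\Box}\Re\Tr U(\Box)\Bigr)
\]
with respect to product Haar measure, where each plaquette $\Box$ is counted once. This is the normalization of \cite{chatterjee, jafarov}. A \emph{state} is a weak limit of these measures along a sequence of tori with sides tending to infinity. We write $\ee$ for expectation and $\tr$ for the normalized trace. The Wilson loop variable of a loop $l$ is $W_l=\Tr U(l)$.

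Every state is invariant under the symmetries of $\zz^3$ and is reflection positive \cite{os}. That is, if $\Theta$ is the reflection in the plane $x_i=0$ and $F$ is a bounded measurable function of the edges in $\{x_i\ge0\}$, then
\begin{equation}\label{rp}
\ee\bigl[\,\overline{F\circ\Theta}\,F\bigr]\ge0 .
\end{equation}
On a torus this holds because, given the two fixed planes, the two halves are independent and have mirror image laws. It passes to the limit for continuous local $F$, and then extends by density.

For a random matrix $X$ let
\[
\|X\|_p=\bigl(\ee\tr(X^*X)^{p/2}\bigr)^{1/p}.
\]
These norms satisfy the triangle and H\"older inequalities, and do not increase under multiplication by random contractions \cite{px}. For a field, $\|X\|_p$ is the supremum over the edges under consideration. The \emph{block fields} are
\[
B_0=U,\qquad B_{k+1}=RB_k .
\]
Thus $B_k$ is a contraction field on $L_k\zz^3$.

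\section{Results}\label{results}

Our main result is the following.

\begin{thm}\label{main}
There are absolute constants $\kappa$ and $u_*$, and for each $p\ge2$ a constant $C_p$ depending only on $p$, with the following property. For every $N\ge1$, every closed subgroup $G\subseteq U(N)$, every $\beta\ge e^{u_*}$, every state and every $k\le k_*$,
\[
\|B_k(\Box)-1\|_p\le C_p\Bigl(\frac{L_k}{\beta}\Bigr)^{1/2},\qquad
\|B_k(e)B_k(e)^*-1\|_p\le C_p\Bigl(\frac{L_k}{\beta}\Bigr)^{3/4}
\]
for all plaquettes $\Box$ and edges $e$ of $L_k\zz^3$.
\end{thm}

The first bound has the size of the averaged flux of a free gauge field. It involves only the physical length $L_k/\beta$, with no logarithm of the cutoff, and by \eqref{top} it reaches a physical length of order one.

Related work in three dimensions includes the phase cell program of Federbush \cite{federbush}, the continuum limit for $U(1)$ \cite{gross}, the local construction of the Langevin dynamics \cite{cchs}, and its lattice approximation in the abelian case \cite{cqs}. Cao and Chatterjee \cite{cc} reduce tightness to a curvature bound for the field smoothed by the Yang--Mills heat flow. Theorem \ref{main} is a bound of that kind for block averages; we do not treat the heat flow. See \cite{survey} for more history.

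The theorem allows the two limits to be taken at arbitrary relative speeds. Below, a closed path in $\zz^3$ is regarded as a path in $L_k\zz^3$ by scaling, and $|l|$ is its number of edges.

\begin{cor}\label{limit}
Let $\beta_n\to\infty$, and let the orders $N_n$, the groups and the states be arbitrary. Along a subsequence, the limits
\[
\ell_j=\lim L_{k_*-j}/\beta_n,\qquad f_j(l)=\lim\ee\tr B_{k_*-j}(l)
\]
exist for all $j\ge0$ and all closed paths $l$. The lengths $\ell_j$ are positive and decrease to zero. The function $f_j$ is obtained from $f_{j+1}$ by block averaging with factor $\ell_j/\ell_{j+1}$, and
\[
|f_j(l)-1|\le C|l|^2\sqrt{\ell_j}
\]
with an absolute constant $C$.
\end{cor}

When $N_n\to\infty$, the consistent family $(f_j)$ is a subsequential continuum master field, observed at the resolutions $\ell_j$. The content of the corollary is the last inequality, which shows that the holonomies do not become disordered in the limit. We do not exclude the possibility that $f_j\equiv1$.

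The next corollary concerns ordinary Wilson loops. Let $\area(l)$ be the least number of plaquettes, counted with multiplicity, in an integer $2$-chain with boundary $l$.

\begin{cor}\label{tension}
Let $\beta\ge e^{u_*}$. Let $f(l)=\ee W_l/N$ for some group and state, or let $f$ be a pointwise limit of such functions as $N\to\infty$. Suppose that for some $c<\infty$,
\[
|f(l)|\le c^{|l|}e^{-\sigma\area(l)}\qquad\text{for all loops } l.
\]
Then $\sigma\le C/\beta^2$, where $C$ is an absolute constant.
\end{cor}

An area law of this form holds for the master field at strong coupling \cite{chatterjee, jafarov}. At weak coupling, the classical argument of Seiler \cite{seiler} bounds $\sigma$ by a quantity of order $1/\beta$, which is infinite in physical units. The order $1/\beta^2$ is the one predicted for $SU(N)$ in \cite{kkn} and observed numerically in \cite{bt}.

\section{Preliminary lemmas}\label{prelim}

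From now on $C$ denotes an absolute constant that may change from line to line, also when it is an exponent. It does not depend on the following parameters, which are chosen in this order: a small $\lambda>0$; $\ep=\min\{\lambda/50,1/400\}$; a small $\kappa>0$; a number $\nu$ with $(1-\kappa)^{-\nu}\ge10^4$; and a large $u_*$. Put
\[
p_k=u_k^\nu,\qquad \theta_k=g_k^{0.9}.
\]
Since $u_{k+1}\le(1-\kappa)u_k$ and $K_k\le3g_k^{-2\kappa}$, we can arrange that for each of the finitely many constants $C$ that occur,
\begin{equation}\label{params}
K_k^C\le g_k^{-\ep},\qquad Cp_k^5+C\sqrt{\log K_k}\le K_k^\ep,\qquad p_k\ge10^4p_{k+1}.
\end{equation}
Also $g_k$ is as small as we wish, and $k_*\le\log\beta\le\beta^{\ep/4}$. These facts are used without comment. We write $K$ for $K_k$ when the level is clear, and $O_p(b)$ for a random matrix with $\|\cdot\|_p\le Cb$.

Write points of $\zz^3$ as $(y,t)$ with $y\in\zz^2$, and call the third direction vertical. The \emph{planar block fields} are
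\[
V_0(e,t)=U(e+(0,0,t)),\qquad V_{k+1}(\cdot,t)=RV_k(\cdot,t),
\]
where $R$ is the two-dimensional block average. Both $B_k(e)$ and $V_k(e,t)$ depend only on edges within distance $L_k/2$ of $e$. We say that \emph{level $k$ is flat} if all defects of $B_k$ and $V_k$ have $\|\cdot\|_{p_k}\le g_k^{0.95}$. In the rest of this section and in the next one, $(X_k)$ stands for either $(B_k)$ or $(V_k(\cdot,0))$.

\begin{lmm}\label{axial}
If level $k$ is flat, then on any box of $L_k\zz^d$ with at most $10K$ edges per side there is a random gauge transformation $h$ with $\|X_k^h-1\|_{p_k}\le\theta_k$.
\end{lmm}
\begin{proof}
Replace each $X_k(e)$ by a unitary polar factor. In norm, the change is at most the unitarity defect. Choose $h$ so that the unitary field is $1$ on a comb-shaped spanning tree. Its value on any other edge is then a product of at most $CK$ conjugates of plaquette products. Thus $\|X_k^h-1\|_{p_k}\le CKg_k^{0.95}\le\theta_k$.
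\end{proof}

For a field $\alpha$ with skew-Hermitian values, let $Q\alpha(e)$ be the average of the sum of $\alpha$ along the $K$ straight steps of $\pi$. Let $\Omega_\alpha(y)$ be the average of the sum of $\alpha$ along the connector at $y$.

\begin{lmm}\label{linear}
Let $X$ be a contraction field with $\|X-1\|_{2p}\le b$, and let $\alpha=\sk X$. Then $\|RX-1\|_{2p}\le K^Cb$ and
\[
RX(e)=1+Q\alpha(e)+\Omega_\alpha(y)-\Omega_\alpha(y')+O_p(K^Cb^2).
\]
The unitarity defects of $RX$ are $O_p(K^Cb^2)$.
\end{lmm}
\begin{proof}
Telescoping once gives $X(\pi)=1+O_{2p}(Kb)$. Telescoping twice gives $X(\pi)=1+\sum_{e'\in\pi}(X(e')-1)+O_p(K^2b^2)$. Now use that $\chi(1+A)-1-\sk A$ contains only terms of degree at least two in $A$. The last claim holds because the linear term is skew-Hermitian.
\end{proof}

The matrix $X_k(e)$ depends on edges beyond the endpoints of $e$, which is inconvenient for reflections. We therefore define \emph{tapered} fields by $\widetilde X_0=X_0$ and
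\[
\widetilde X_{k+1}(e)=\widetilde X_k(e_1)X_k(e_2)\cdots X_k(e_{K-1})\widetilde X_k(e_K),
\]
where $e_1,\dots,e_K$ are the edges of $L_k\zz^d$ along $e$. By induction, $\widetilde X_k(e)$ depends only on edges in the closed slab between the planes through $y$ and $y'$ normal to $e$.

\begin{lmm}\label{taper}
If all levels below $k$ are flat, then $\|\widetilde X_k-X_k\|_{p_k}\le g_k^{0.8}$.
\end{lmm}
\begin{proof}
By Lemmas \ref{axial} and \ref{linear}, $X_{j+1}(e)=X_j(e_1\cdots e_K)+O_{p_j}(K^C\theta_j)$ for $j<k$. The claim follows by induction, since $2g_j^{0.8}+K^C\theta_j\le g_{j+1}^{0.8}$.
\end{proof}

\section{Sums of odd observables}\label{odd}

We enlarge the probability space by a field $\xi$ on the plane $x_3=0$. It is independent of $U$, and its values on positively oriented edges are independent complex matrices with density proportional to $\exp(-2N\beta\Tr\xi^*\xi)$. The pair $(U,\xi)$ is invariant under horizontal translations and reflections, and satisfies \eqref{rp} for $i=1,2$. In this section the configuration is $(U,\xi)$ if $i\le2$, and $U$ if $i=3$.

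Fix $i$ and an integer $\ell\ge1$, and let $\vartheta$ be the reflection $x_i\mapsto\ell-x_i$. For a function $F$ of the configuration in the slab $0\le x_i\le\ell$, let $F_t$ be its translate by $t\ell$ in direction $i$.

\begin{thm}\label{oddthm}
Let $\Psi,\Psi',a$ be matrix-valued functions of the slab, with $\Psi,\Psi'$ unitary. Suppose that
\[
\Psi\circ\vartheta=\Psi^*,\qquad\Psi'\circ\vartheta=\Psi'^*,\qquad a\circ\vartheta=-\Psi^*a\Psi' .
\]
Put $P_t=\Psi_0\cdots\Psi_{t-1}$ and $P_t'=\Psi_0'\cdots\Psi_{t-1}'$. Then for all $n\ge1$ and $p\ge2$,
\[
\Bigl\|\sum_{t=0}^{n-1}P_ta_tP_t'^*\Bigr\|_p\le Cp\sqrt n\,\|a\|_{4p}.
\]
\end{thm}

For reversible Markov chains, inequalities of this type come from forward and backward martingales \cite{lz, npss}. We use only reflection positivity. The interpolation for products of exponentials below is borrowed from \cite{sbt}. We also need Berger's power inequality \cite{pearcy}: for a bounded operator $T$ on a complex Hilbert space, the numerical radius $w(T)=\sup_{\|v\|=1}|\langle v,Tv\rangle|$ satisfies $w(T^n)\le w(T)^n$.

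\begin{proof}
Replace $\Psi$ by $\Psi\oplus\Psi'$ and $a$ by $\bigl(\begin{smallmatrix}0&a\\a^*&0\end{smallmatrix}\bigr)$. We may then assume that $\Psi'=\Psi$ and that $a$ is Hermitian. Write $S(a)$ for the sum.

\emph{Step 1: transfer operators.} On bounded matrix-valued functions of the half space $x_i\ge0$, the form $\langle F,F'\rangle=\ee\tr((F\circ\Theta)^*F')$ is nonnegative by \eqref{rp}. Let $\mathcal H$ be the associated Hilbert space. Suppose that $\mathcal K$ is a function of the slab with values in the linear maps on matrices, of norm at most $b$ for the Hilbert--Schmidt inner product. Define $\widehat{\mathcal K}F=\mathcal K(F_1)$, where $F_1$ is the translate of $F$ by $\ell$.

Applying $\vartheta$ inside the expectation shows that the adjoint of $\widehat{\mathcal K}$ is the operator associated with $(\mathcal K\circ\vartheta)^*$. With $T=\widehat{\mathcal K}^*\widehat{\mathcal K}$, repeated use of the Cauchy--Schwarz inequality gives
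\[
\langle F,TF\rangle\le\langle F,F\rangle^{1-2^{-m}}\langle F,T^{2^m}F\rangle^{2^{-m}}.
\]
The last inner product is at most $b^{2^{m+1}}\sup\tr F^*F$. Letting $m\to\infty$, we find $\|\widehat{\mathcal K}\|\le b$.

\emph{Step 2: the case $p=2$.} Let $a$ be bounded, and let $T_0$ be the operator associated with $F\mapsto\Psi F\Psi^*$. It is a self-adjoint contraction. Since $a$ is odd, for $s<t$ we have
\[
\ee\tr(P_sa_sP_s^*P_ta_tP_t^*)=-\langle a,T_0^{t-s-1}a\rangle .
\]
The sum $\sum_{0\le s<t<n}x^{t-s-1}=\sum_{m=0}^{n-2}(n-1-m)x^m$ is nonnegative on $[-1,1]$. Hence $\|S(a)\|_2\le\sqrt n\,\|a\|_2$.

\emph{Step 3: contractions.} Suppose that $a$ is a contraction. For complex $z$ let $T_z$ be the operator associated with $F\mapsto e^{za}\Psi F\Psi^*e^{\bar za}$. The hypotheses give $T_z^*=T_{-\bar z}$. Let $x=\Re z$. The map defining $T_z$ is a unitary conjugation that does not depend on $x$, followed by the exponential of $x$ times the map $F\mapsto aF+Fa$. By Step 1, the self-adjoint and skew-adjoint parts of $T_z$ have norms at most $\cosh2x$ and $|\sinh2x|$. So $w(T_z)^2\le\cosh4x\le e^{8x^2}$.

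Consider the entire function $E(z)=\prod_{t=0}^{n-1}\exp(zP_ta_tP_t^*)$. By the power inequality,
\[
\|E(z)\|_2^2=\langle1,T_z^n1\rangle\le e^{4nx^2}.
\]
On the imaginary axis $E(z)$ is unitary. Apply the three lines theorem for noncommutative $L^p$ spaces \cite{px} between this axis and a line $\Re z=x$ with $|x|\le n^{-1/2}$. It gives $\|E(z)\|_p\le e^2$ whenever $|\Re z|\le2/(p\sqrt n)$. Since $S(a)=E'(0)$, Cauchy's formula yields $\|S(a)\|_p\le Cp\sqrt n$.

\emph{Step 4: the general case.} Normalize so that $\|a\|_{4p}=1$. Using spectral projections, put $a^{(0)}=a1_{\{|a|\le1\}}$ and $a^{(m)}=a1_{\{2^{m-1}<|a|\le2^m\}}$ for $m\ge1$. These are odd functions of $a$, so they satisfy the same hypothesis. For $m\ge1$ we have $\|a^{(m)}\|_2\le2^m2^{-2p(m-1)}$. Interpolate by H\"older's inequality between Step 2, with weight $1/(p-1)$, and Step 3 with exponent $2p$. This gives $\|S(a^{(m)})\|_p\le Cp\sqrt n\,2^{-m}$, and we sum over $m$.
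\end{proof}

Call a random field $D$ on $L_k\zz^d$ \emph{admissible} if $D(e)$ is a function of the configuration within distance $L_k$ of $e$, and this function commutes with the translations and coordinate reflections of $L_k\zz^d$.

\begin{cor}\label{line}
Suppose that the levels below $k$ are flat and that $D$ is admissible. Let $I$ be a straight path of at most $K$ edges in $L_k\zz^d$, and let $h$ be a random gauge transformation with $\|X_k^h-1\|_{p_k}\le\theta_k$ on $I$. Then for $2\le p\le p_k/2$,
\[
\Bigl\|\sum_{e\in I}\sk D^h(e)\Bigr\|_p\le Cp\sqrt K\,\|D\|_{4p}.
\]
\end{cor}
\begin{proof}
Choose a unitary polar factor $v(A)$ of each matrix $A$, measurably and with $v(A^*)=v(A)^*$. Put $v(e)=v(\widetilde X_k(e))$. For three consecutive edges $e_-,e,e_+$ on a line, let
\[
\Psi=\Psi'=v(e_-ee_+),\qquad a=v(e_-)\sk\bigl(D(e)v(e)^*\bigr)v(e_-)^* .
\]
These are functions of a slab of thickness $3L_k$, and they satisfy the hypotheses of Theorem \ref{oddthm}. Split $I$ into three residue classes and apply the theorem to each. This bounds the sum of the matrices $\sk(D(e)v(e)^*)$, transported by $v$ to the start of $I$, by $Cp\sqrt K\|D\|_{4p}$. By Lemma \ref{taper}, $\|v^h-1\|_{p_k}\le Cg_k^{0.8}$ on $I$. So in the gauge $h$, replacing every $v(e)$ by $1$ costs at most $CK^2g_k^{0.8}\|D\|_{2p}\le\|D\|_{2p}$.
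\end{proof}

\section{Gaussian domination}\label{gd}

Let $V_0=V_0(\cdot,0)$, and let $V_0'(e)$ be the product of $U$ along the other three sides of the vertical plaquette above $e$. Put
\[
\delta_0=V_0'-V_0,\qquad M=\tfrac12(V_0+V_0'),\qquad Z=M+\xi .
\]
Give planar fields the real inner product $\langle X,X'\rangle=\sum_e\Re\Tr X(e)^*X'(e)$, summed over positively oriented edges, with norm $|\cdot|$. Lipschitz constants in this section refer to this norm and to the unnormalized Hilbert--Schmidt norm on matrices.

\begin{thm}\label{gdthm}
Let
\[
Y=\sum_ic_iA_i(Z)\,\delta_0(e_i)\,A_i'(Z)
\]
be a finite sum with real $c_i$, where $A_i,A_i'$ are $\sqrt\beta$-Lipschitz, contraction-valued functions of finitely many edges. Let $m(e)$ be the sum of $|c_i|$ over the indices with $e_i\in\{e,e^{-1}\}$, and suppose that $\sum_em(e)^2\le C$. Then $\|Y\|_p\le Cp\beta^{-1/2}$ for all $p\ge2$. The same bound holds if $\delta_0$ is replaced by $\xi$ and the coefficients are arbitrary contraction-valued functions of $U$.
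\end{thm}

The proof rests on the following lemma. For constant $w$ it is Gaussian domination in the sense of \cite{fss}, a method that was first applied to nonabelian gauge fields in \cite{bs}.

\begin{lmm}\label{shift}
Let $w$ be a Lipschitz map from planar fields to planar fields that involves only finitely many edges. Suppose that $|w|^2\le1/(4\beta)$, and that almost everywhere its derivative has operator norm at most $1/2$ and $\|\nabla w\|_{\rm HS}^2\le N/2$. Then
\[
\ee\exp\bigl(2N\beta\langle w(Z),\delta_0\rangle\bigr)\le e^N .
\]
\end{lmm}
\begin{proof}
After integrating out $\xi$, the integrand is continuous and local. So it suffices to work on a large torus, of side $n$ say. The vertical plaquettes between two adjacent planes have weight proportional to
\[
e^{-N\beta|V'-V|^2/2}=c\int e^{-N\beta|Z-V|^2-N\beta|Z-V'|^2}\,dZ ,
\]
where $V$ is the lower plane and $V'$ is the upper plane, gauge transformed by the vertical edges. The variable $Z$ in this integral has exactly the conditional law defined above.

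Let $\mathcal A$ be the operator with kernel $\sqrt c\,e^{-N\beta|Z-V|^2}$, from $L^2(dZ)$ to $L^2$ of product Haar measure. Let $\Pi$ be the projection onto gauge invariant functions, and let $\mathcal V$ be multiplication by the weight of the horizontal plaquettes. The operators $\Pi$ and $\mathcal V$ are positive and commute. The partition function is therefore $\Tr\mathcal T^n$, where $\mathcal T=\mathcal A^*\Pi\mathcal V\mathcal A\ge0$.

Completing squares shows that inserting $\exp(2N\beta\langle w(Z),V'-V\rangle)$ replaces one factor $\mathcal A\mathcal A^*$ by $\mathcal A\mathcal W\mathcal A^*$, where
\[
\langle\phi,\mathcal W\psi\rangle=\int e^{2N\beta|w(Z)|^2}\,\overline{\phi(Z-w(Z))}\,\psi(Z+w(Z))\,dZ .
\]
The expectation is thus $\Tr(\mathcal W\mathcal T^n)/\Tr\mathcal T^n\le\|\mathcal W\|$. The maps $Z\mapsto Z\pm w(Z)$ are bi-Lipschitz bijections, and their Jacobians satisfy
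\[
J_+J_-=\det\bigl(1-(\nabla w)^2\bigr)\ge\exp\bigl(-2\|\nabla w\|_{\rm HS}^2\bigr)\ge e^{-N}.
\]
Multiply and divide the integrand by $(J_+J_-)^{1/2}$. The Cauchy--Schwarz inequality then gives $\|\mathcal W\|\le e^{N/2}e^{N/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gdthm}]
Fix unit vectors $v,v'\in\mathbb C^N$. Then $\Re(v^*Yv')=\langle F(Z),\delta_0\rangle$, where $F(Z)(e)$ is a sum of terms $c_i(A_i^*v)(A_i'v')^*$ or their adjoints. Hence $|F|^2\le C$. The derivative of $(A_i^*v)(A_i'v')^*$ has norm at most $2\sqrt\beta$ and real rank at most $4N$. It follows that $\nabla F$ has operator norm at most $C\sqrt\beta$, and that $\|\nabla F\|_{\rm HS}^2\le CN\beta$.

Apply Lemma \ref{shift} to $w=c\beta^{-1/2}F$, with a small absolute constant $c$. The probability that $\Re(v^*Yv')>s\beta^{-1/2}$ is at most $e^{N-2cNs}$. The unit sphere has a $1/4$-net with at most $9^{2N}$ points. So the operator norm of $Y$ exceeds $2s\beta^{-1/2}$ with probability at most $e^{CN-2cNs}$, which implies the claim.

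In the second case, given $U$, the variable $\Re(v^*Yv')$ is a centered Gaussian with variance at most $C/(N\beta)$. The same net argument applies.
\end{proof}

In particular, $\|\delta_0\|_p+\|\xi\|_p\le Cp\beta^{-1/2}$ for all $p\ge2$.

\section{Vertical transport of planar block fields}\label{planar}

To compare the planar block fields at two adjacent heights, we need vertical edges that are averaged on the same scale. For planar contraction fields $V,V'$ on $L_k\zz^2$ define
\[
\omega_{V,V'}(y)=\sk\avg V(\gamma)V'(\gamma)^*,\qquad
\cn(V,V')=(RV')^{\exp\omega_{V,V'}},
\]
where $\gamma$ is the connector at $y\in L_{k+1}\zz^2$. Note that $\omega_{V',V}=-\omega_{V,V'}$ and $\cn(V,V)=RV$.

Let $\Psi_0(y,t)$ be the value of $U$ on the edge from $(y,t)$ to $(y,t+1)$. Define inductively
\[
V_k'(\cdot,t)=V_k(\cdot,t+1)^{\Psi_k(\cdot,t)},\qquad
\Psi_{k+1}(y,t)=\exp\bigl(\omega_{V_k(\cdot,t),V_k'(\cdot,t)}(y)\bigr)\Psi_k(y,t),
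\]
and put $\delta_k=V_k'-V_k$. The matrix $\Psi_k(y,t)$ is unitary and depends only on the slab $t\le x_3\le t+1$. By the antisymmetry of $\omega$, the reflection of this slab sends it to its adjoint. Moreover $V_{k+1}'=\cn(V_k,V_k')$.

More generally, we can iterate the map $(V,V')\mapsto(RV,\cn(V,V'))$ starting from any pair of contraction fields on $\zz^2$. After $j$ steps we obtain $(R^jV,(R^jV')^{\Phi_j})$ for a gauge transformation $\Phi_j$ with $\Phi_0=1$. Let $\cd_j(V,V')$ be the second member of this pair minus the first. Thus $\delta_j=\cd_j(V_0,V_0')$. The definition of $\omega$ gives
\begin{equation}\label{phi}
\|\Phi_{j+1}-\Phi_j\|_p\le CK_j\|\cd_j(V,V')\|_p,\qquad
\cd_j(V',V)=-\cd_j(V,V')^{\Phi_j^*}.
\end{equation}

The maps $R$ and $\cn$ are built from products of at most $CK$ contractions and from exponentials of skew-Hermitian matrices. By H\"older's inequality, their derivatives of order $n\le3$ are bounded by $K^C$ as multilinear maps from $\|\cdot\|_{np}$ to $\|\cdot\|_p$, uniformly on the convex set of contraction fields. Let $\cl_V$ be the derivative of $\cn$ in its second argument at $(V,V)$. Then
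\begin{align}
\cn(V,V')-RV&=\cl_V(V'-V)+O_p\bigl(K^C\|V'-V\|_{2p}^2\bigr),\label{taylor}\\
\|(\cl_V-\cl_{V'})X\|_p&\le K^C\|V-V'\|_{2p}\|X\|_{2p}.\label{lip}
\end{align}

By Lemma \ref{linear}, the connector terms cancel at $V\equiv1$, and $\cl_1X=Q\sk X$. Write $Q\alpha(e)=\sum_{e'}q(e,e')\alpha(e')$, with both edges positively oriented. The nonnegative matrix $q$ has row sums $K$ and column sums $1/K$. By Schur's test its norm on $\ell^2$ is at most $1$. This is where the dimension of the plane matters.

\begin{lmm}\label{decomp}
One can write $\cl_V=Q_V+E_V$, where $Q_VX(e)$ is an average of expressions
\[
\tfrac12\sum_{e'}q(e,e')\bigl(V(\pi_1)X(e')V(\pi_2)-V(\pi_3)X(e')^*V(\pi_4)\bigr),
\]
and $E_VX(e)$ is a sum of terms $cAX(e')A'$ with $\sum|c|\le K^C$. In each of these terms, one of $A,A'$ is a path product, and the other is a path product with one defect of $V$ inserted. All paths have length at most $CK$ and stay within distance $(L_{k+1}-L_k)/2$ of $e$. The decomposition commutes with gauge transformations, translations, reflections and reversal of $e$.
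\end{lmm}
\begin{proof}
By the product rule, $\cl_VX(e)$ is a combination of terms $V(\pi)X(e')V(\pi')$, with total absolute coefficient at most $K^C$. Here $e'$ has either orientation and $\pi e'\pi'$ runs from $y$ to $y'$. For each $e'$ fix one standard choice of $\pi$ and $\pi'$. Any other choice can be turned into it, inside the rectangle, by at most $K^C$ moves that cross a plaquette or insert or erase a backtrack. Each move produces one term containing a defect. The coefficients of the standard terms do not depend on $V$, so they can be read off from $\cl_1=Q\sk$. Finally, average the decomposition over the reflections that preserve the undirected edge $e$, and transport it to the other edges by symmetry.
\end{proof}

For a matrix $F$, let $[F]$ be obtained by lowering to $\theta_k$ all singular values that exceed $\theta_k$. This is the Hilbert--Schmidt projection onto a convex set, so it is $1$-Lipschitz. Let $\cl_V^\flat$ be the operator obtained from $Q_V+E_V$ by replacing each defect $F$ with $[F]$.

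\begin{lmm}\label{propagate}
Suppose that the levels up to $k<k_*$ are flat, and let $2\le p\le8p_{k+1}$.
\begin{itemize}
\item[(i)] If $X$ is admissible, then $\|\cl_{V_k}X\|_p\le K^{1/2+\ep}\|X\|_{4p}$.
\item[(ii)] If the defects of a contraction field $V$ have $\|\cdot\|_{p_k}\le5g_k^{0.95}$, then $\|(\cl_V-\cl_V^\flat)X\|_p\le g_k^4\|X\|_{2p}$ for every field $X$.
\end{itemize}
\end{lmm}
\begin{proof}
In the gauge of Lemma \ref{axial}, \eqref{lip} gives $\cl_{V_k}X=Q\sk X+O_p(K^C\theta_k\|X\|_{2p})$. The main term is an average of sums along straight paths, so (i) follows from Corollary \ref{line}. For (ii), use $\|F-[F]\|_{2p}\le\theta_k^{-99}\|F\|_{200p}^{100}\le Cg_k^{5.9}$.
\end{proof}

The field $Z$ is not a contraction field, so we first apply the map
\[
\varphi(A)=2A(1+A^*A)^{-1}.
\]
Its values are contractions, and it fixes unitary matrices. It is a corner of $(H+i)^{-1}+(H-i)^{-1}$, where $H=\bigl(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\bigr)$. Hence its derivatives of order at most three are bounded everywhere, in the same sense as above, and it is $C$-Lipschitz. At a unitary matrix $V$ its derivative is $X\mapsto(X-VX^*V)/2$. Working at height $0$, define
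\begin{align*}
z_0&=\varphi(Z),& z_{k+1}&=Rz_k,\\
Y_0&=\delta_0,& Y_{k+1}&=\cl_{z_k}^\flat Y_k,\\
\Xi_0&=\tfrac12(\xi-V_0\xi^*V_0),& \Xi_{k+1}&=\cl_{V_k}^\flat\Xi_k .
\end{align*}
The next lemma needs no flatness assumption.

\begin{lmm}\label{gauss}
For all $k\le k_*$ and $p\ge2$, $\|Y_k\|_p+\|\Xi_k\|_p\le Cp\beta^{-1/2}$.
\end{lmm}
\begin{proof}
We check the hypotheses of Theorem \ref{gdthm}. Write $[F]=\theta_j\cdot([F]/\theta_j)$. Then $\cl^\flat$ at level $j$ is a sum of terms $cAX(e')A'$ in which $A,A'$ are contractions. The total absolute coefficient for the pair $(e,e')$ is at most $q(e,e')+K_j^C\theta_j$, and it vanishes unless $e'$ is within distance $L_{j+1}$ of $e$. This matrix of coefficients has norm at most $1+K_j^C\theta_j$ on $\ell^2$. Since $\sum_jK_j^C\theta_j\le1$, composing the levels gives $\sum m(e')^2\le C$. This proves the bound for $\Xi_k$.

For $Y_k$ we also need Lipschitz constants. Choose one of the $n+1$ points at graph distance $n$ in a closed quadrant uniformly, and then a uniform shortest path to it. The position of the path after $r\le n$ steps is uniform among the $r+1$ possibilities, as in P\'olya's urn. Hence a planar connector visits a given vertex at graph distance $r$ with probability at most $C/(r+1)$. The mean numbers of crossings of the edges by $\pi$ therefore have squares summing to at most $C\log K$.

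Each fine edge is used by at most $C$ coarse edges, and $\chi$ is $3$-Lipschitz on contractions. So $R$ is $C\sqrt{\log K}$-Lipschitz, and by \eqref{params} the map $Z\mapsto z_j$ is $C\beta^\ep$-Lipschitz. The coefficients of $Y_k$ are products of contractions, with Lipschitz constant at most $\sum_jK_j^C\theta_j^{-1}\beta^\ep\le\beta^{0.45+3\ep}\le\sqrt\beta$.
\end{proof}

\section{The one-step estimate}\label{onestep}

We now show that moving a planar block field up by one lattice unit changes it by order $\beta^{-1/2}$, at every scale.

\begin{thm}\label{stepthm}
Let $k\le k_*$, and suppose that the levels below $k$ are flat. Then $\|\delta_k\|_p\le Cp\beta^{-1/2}$ for $2\le p\le4p_k$.
\end{thm}
\begin{proof}
By translation invariance we work at height $0$. We compare $\delta_k$ with $Y_k$. A first comparison loses a small power of $\beta$. The loss comes from the smallest scales, and it is recovered by a cancellation between $\xi$ and $-\xi$.

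\emph{Step 1: a preliminary bound.} Let $\delta_j^Z=\cd_j(V_0,z_0)$. Let $\Phi_j$ and $\Phi_j^Z$ be the gauge transformations belonging to the pairs $(V_0,V_0')$ and $(V_0,z_0)$. The fields
\[
r_j=\delta_j-Y_j,\qquad s_j=\delta_j^Z-\tfrac12Y_j-\Xi_j
\]
are admissible. We claim that for $j\le k$,
\begin{equation}\label{first}
\|r_j\|_{8p_j},\ \|s_j\|_{8p_j}\le\rho_j:=\beta^{-1+5\ep}L_j^{1/2+2\ep}+\beta^{-1/2}g_j^2 .
\end{equation}
We have $r_0=0$. Also $V_0\delta_0^*V_0=-\delta_0-\delta_0\delta_0^*V_0$, because $V_0$ and $V_0'$ are unitary. Taylor's formula for $\varphi$ at $V_0$ therefore shows that $s_0$ is of second order in $\delta_0$ and $\xi$. So \eqref{first} holds for $j=0$.

Suppose that it holds up to level $j$. Note that $\rho_j$ increases with $j$ and is at most $2\beta^{-1/2+7\ep}$. By Lemma \ref{gauss} and \eqref{phi}, each of
\[
\delta_j,\quad\delta_j^Z,\quad Y_j,\quad\Phi_j-1,\quad\Phi_j^Z-1,\quad z_j-V_j
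\]
has $\|\cdot\|_{8p_j}$ norm at most
\[
n_j:=\beta^\ep(\beta^{-1/2+\ep}+2\rho_j)\le\beta^{-1/2+9\ep}\le g_j^{0.95}.
\]
Let $j<k$. Then the defects of $z_j$ have $\|\cdot\|_{p_j}\le5g_j^{0.95}$. By \eqref{taylor},
\begin{align*}
r_{j+1}&=\cl_{V_j}r_j+(\cl_{V_j}-\cl_{z_j}^\flat)Y_j+O_{8p_{j+1}}(K^Cn_j^2),\\
s_{j+1}&=\cl_{V_j}s_j+\tfrac12(\cl_{V_j}-\cl_{z_j}^\flat)Y_j+(\cl_{V_j}-\cl_{V_j}^\flat)\Xi_j+O_{8p_{j+1}}(K^Cn_j^2).
\end{align*}
Estimate $\cl_{V_j}-\cl_{z_j}$ by \eqref{lip}, and the truncation errors by Lemma \ref{propagate}(ii) and Lemma \ref{gauss}. We obtain
\begin{equation}\label{rec}
r_{j+1}=\cl_{V_j}r_j+O_{8p_{j+1}}\bigl(K^Cn_j^2+\beta^{-1/2}g_j^2\bigr),
\end{equation}
and the same for $s_{j+1}$. The error is at most $C\rho_j$. By Lemma \ref{propagate}(i), both remainders at level $j+1$ are at most $(K^{1/2+\ep}+C)\rho_j\le\rho_{j+1}$. This proves \eqref{first}.

If $L_k<\beta^\lambda$, then $\rho_k\le2\beta^{-1/2}$ and we are done. Otherwise let $i\le k$ be the first level with $L_i\ge\beta^\lambda$, so that $L_i\le\beta^{2\lambda}$.

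\emph{Step 2: cancellation at level $i$.} Let $Y_j^\pm$ be the field $Y_j$ computed from $Z=M\pm\xi$. Step 1 applies to both signs. Put $\bar r_j=\delta_j-(Y_j^++Y_j^-)/2$. We claim that
\begin{equation}\label{cancel}
\|\bar r_i\|_{4p_i}\le\beta^{-1+19\ep}.
\end{equation}
All errors in this step are measured in $\|\cdot\|_{4p_i}$. By the chain rule, $\cd_i$ has derivatives of order at most three bounded by $L_i^C$, and
\[
\Lambda(Z):=\cl_{z_{i-1}}\cdots\cl_{z_0}=\partial_2\cd_i(\varphi(Z),\varphi(Z)).
\]
Fix $\lambda$ so small that $L_i^C\beta^{-3/2+\ep}\le\beta^{-1}$ for the constants $C$ in this step.

Removing the truncations one at a time changes $Y_i^\pm$ by at most $L_i^C\beta^{-1/2}g_i^2$. Thus $Y_i^\pm=\Lambda(M\pm\xi)\delta_0+O(\beta^{-1})$. The terms linear in $\xi$ cancel in the mean of the two signs. Moreover $\varphi(M)-M$ is of second order in $\delta_0$, since $1-M^*M=\delta_0^*\delta_0/4$. Hence
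\[
\tfrac12(Y_i^++Y_i^-)=\partial_2\cd_i(M,M)\delta_0+O(\beta^{-1}).
\]
On the other hand, the function
\[
t\mapsto\tfrac12\cd_i\bigl(M-\tfrac t2\delta_0,M+\tfrac t2\delta_0\bigr)-\tfrac12\cd_i\bigl(M+\tfrac t2\delta_0,M-\tfrac t2\delta_0\bigr)
\]
is odd on $[-1,1]$. Since $\cd_i(V,V)=0$, its derivative at $0$ is $\partial_2\cd_i(M,M)\delta_0$. Its value at $1$ differs from this derivative by a cubic term, which is $O(\beta^{-1})$. By \eqref{phi}, that value is also $(\delta_i+\delta_i^{\Phi_i^*})/2=\delta_i+O(n_i^2)$. This proves \eqref{cancel}.

\emph{Step 3: the remaining levels.} The field $\bar r_j$ is admissible and satisfies \eqref{rec}, in which $K^Cn_j^2\le\beta^{-1+19\ep}$. Starting from \eqref{cancel}, the induction of Step 1 now gives
\[
\|\bar r_j\|_{4p_j}\le\beta^{-1+20\ep}(L_j/L_i)^{1/2+2\ep}+\beta^{-1/2}g_j^2\qquad(i\le j\le k).
\]
The first term is at most $\beta^{-1/2+22\ep-\lambda/2}\le\beta^{-1/2}$. Lemma \ref{gauss} completes the proof.
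\end{proof}

Let $\Psi_k(y;s,t)$ be the product of the matrices $\Psi_k$ along the vertical path from $(y,s)$ to $(y,t)$. There is a gauge transformation of $L_k\zz^2\times\zz$ that makes all $\Psi_k$ equal to $1$. We call this a \emph{vertical gauge}.

\begin{cor}\label{variation}
Under the assumptions of Theorem \ref{stepthm}, in a vertical gauge,
\[
\|V_k(\cdot,t)-V_k(\cdot,s)\|_p\le Cp^2\bigl(|t-s|/\beta\bigr)^{1/2}
\]
for all $s,t$ and all $2\le p\le p_k$.
\end{cor}
\begin{proof}
Apply Theorem \ref{oddthm} in the vertical direction, with $\ell=1$, $\Psi=\Psi_k(y,0)$, $\Psi'=\Psi_k(y',0)$ and $a=\delta_k(e,0)$. The sum telescopes to the difference in question.
\end{proof}

\section{Exchanging the order of averaging}\label{exchange}

Define a contraction field $\bar V_k$ on $L_k\zz^3$ as follows. On a vertical edge it equals $\Psi_k(y;t,t+L_k)$. On a horizontal edge at height $t$ it equals
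\[
\bar V_k(e,t)=\frac1{L_k}\sum_{|s|<L_k/2}\Psi_k(y;t,t+s)\,V_k(e,t+s)\,\Psi_k(y';t,t+s)^* .
\]
Thus $\bar V_0=U$. The field $\bar V_k$ is obtained by averaging horizontally at all scales first, and vertically at the end. The following theorem says that it nevertheless satisfies nearly the same recursion as $B_k$.

\begin{thm}\label{exchthm}
Suppose that the levels up to $k<k_*$ are flat. There is a gauge transformation $h_k$ of $L_{k+1}\zz^3$ such that
\[
\|h_k-1\|_{p_{k+1}}\le K^C\theta_k,\qquad
\|\bar V_{k+1}^{h_k}-R\bar V_k\|_{p_{k+1}}\le K^C\theta_k^2 .
\]
The matrix $h_k(y)$ depends only on edges within distance $L_{k+1}/2$ of $y$, and its definition commutes with the translations and coordinate reflections of $L_{k+1}\zz^3$.
\end{thm}

We first compute long products of the matrices $\Psi_{k+1}$. The argument is a dyadic sewing argument of the kind used in \cite{gubinelli, le}.

\begin{lmm}\label{sew}
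Under the same assumptions, fix $y\in L_{k+1}\zz^2$. In a vertical gauge for level $k$, let $\omega(s,t)=\omega_{V_k(\cdot,s),V_k(\cdot,t)}(y)$. Then for $|t-s|\le L_{k+1}$,
\[
\Psi_{k+1}(y;s,t)=e^{\omega(s,t)}+O_{p_{k+1}}(\theta_k^2).
\]
\end{lmm}
\begin{proof}
We may assume that $s<t$. Let $\Gamma_t=V_k(\gamma,t)$ and $b(n)=Kp_k^2(n/\beta)^{1/2}$. By Corollary \ref{variation}, $\Gamma_t-\Gamma_s$ and $\omega(s,t)$ are $O_{p_k}(b(t-s))$. For $s<r<t$ we have the exact identity
\[
\omega(s,r)+\omega(r,t)-\omega(s,t)=\sk\avg(\Gamma_s-\Gamma_r)(\Gamma_r-\Gamma_t)^* .
\]
So the unitary matrices $J(s,t)=e^{\omega(s,t)}$ satisfy
\begin{equation}\label{almost}
J(s,r)J(r,t)=J(s,t)+O_{p_k/2}\bigl(b(t-s)^2\bigr).
\end{equation}
Undoing the gauge transformation turns $J(s,t)$ into a function of the slab between heights $s$ and $t$, which the reflection of that slab sends to its adjoint. Also $J(t,t+1)=\Psi_{k+1}(y,t)$.

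Suppose that $t-s=2^m$. Let $\Pi_j$ be the product of the matrices $J$ over the consecutive subintervals of length $2^j$. Apply Theorem \ref{oddthm} with $\ell=2^{j+1}$ and
\[
\Psi=J(0,2^j)J(2^j,2^{j+1}),\qquad\Psi'=J(0,2^{j+1}),\qquad a=\Psi\Psi'^*-1 .
\]
The sum telescopes to $\Pi_j\Pi_{j+1}^*-1$. By \eqref{almost},
\[
\|\Pi_j-\Pi_{j+1}\|_{p_{k+1}}\le Cp_k2^{(m-j)/2}b(2^j)^2=Cp_k2^{(j-m)/2}b(2^m)^2 .
\]
Summing over $j<m$ gives $\Pi_0=J(s,t)+O_{p_{k+1}}(p_kb(t-s)^2)$.

For general $t-s$, use its binary expansion, and join the pieces in increasing order of length by \eqref{almost}. The errors form a geometric series, so the same bound holds. Finally $p_kb(L_{k+1})^2\le\theta_k^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exchthm}]
At a vertex of $L_{k+1}\zz^3$, form the following random loop. Follow a three-dimensional connector using $\bar V_k$, return vertically to the original height using $\bar V_k$, and come back along a reversed planar connector using $V_k$. Define $h_k$ at this vertex as the exponential of $\sk$ of the average of these products. It has the stated locality and symmetry, and it transforms by conjugation under gauge transformations. We may therefore prove the estimates in any gauge.

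Fix an edge of $L_{k+1}\zz^3$. Take a vertical gauge for level $k$ that agrees with the gauge of Lemma \ref{axial} at the height of one endpoint. By Corollary \ref{variation}, $\|V_k-1\|_{p_k}\le2\theta_k$ on all edges within distance $2L_{k+1}$. Write $\approx$ for equality up to $O_{p_{k+1}}(K^C\theta_k^2)$.

Let $\alpha_t=\sk V_k(\cdot,t)$ and $\Omega(y,t)=\Omega_{\alpha_t}(y)$. Lemmas \ref{linear} and \ref{sew} give
\begin{align*}
V_{k+1}(e,t)&\approx1+Q\alpha_t(e)+\Omega(y,t)-\Omega(y',t),\\
\Psi_{k+1}(y;s,t)&\approx1+\Omega(y,s)-\Omega(y,t).
\end{align*}
The field $\bar\alpha=\sk\bar V_k$ vanishes on vertical edges. On horizontal edges it is the mean of $\alpha_t$ over a window of $L_k$ heights. Now $K$ such windows tile a window of $L_{k+1}$ heights. So the mean of $Q\alpha_t$ over the larger window is $Q\bar\alpha$, where $Q$ is now the three-dimensional operator.

Insert these expansions into the definition of $\bar V_{k+1}$. The terms $\Omega(\cdot,t+s)$ cancel. For every edge $e$ under consideration, horizontal or vertical, with endpoints $x,x'\in L_{k+1}\zz^3$, we get
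\[
\bar V_{k+1}(e)\approx1+Q\bar\alpha(e)+\Omega(x)-\Omega(x').
\]
Lemma \ref{linear} and the definition of $h_k$ give
\[
R\bar V_k(e)\approx1+Q\bar\alpha(e)+\Omega_{\bar\alpha}(x)-\Omega_{\bar\alpha}(x'),\qquad
h_k(x)\approx1+\Omega_{\bar\alpha}(x)-\Omega(x).
\]
Both estimates follow.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $H_0=1$ and $H_{k+1}=H_kh_k$ on $L_{k+1}\zz^3$, and put
\[
D_k=\bar V_k^{H_k}-B_k .
\]
This field is admissible. We prove by induction on $k\le k_*$ that:
\begin{itemize}
\item[(a)] $D_k$ and the unitarity defects of $B_k$ and $V_k$ have $\|\cdot\|_{p_k}\le g_k^{3/2}$;
\item[(b)] the plaquette defects of $B_k$ and $V_k$ have $\|\cdot\|_p\le Cp^2g_k$ for $2\le p\le p_k$.
\end{itemize}
By \eqref{params}, these statements imply that level $k$ is flat. Statement (a) is trivial for $k=0$.

Suppose that (a) holds at level $k$ and that the levels below $k$ are flat. By Corollary \ref{variation}, the vertical plaquette defects of $\bar V_k$ are $O_p(p^2g_k)$. By (a), so are those of $B_k$. The law of $B_k$ is invariant under permutations of the axes, so the bound holds for all its plaquettes. Using (a) again, it holds for the horizontal plaquettes of $\bar V_k$. Corollary \ref{variation} also gives
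\begin{equation}\label{vbar}
\|\bar V_k(\cdot,0)-V_k(\cdot,0)\|_p\le Cp^2g_k
\end{equation}
on horizontal edges, so the bound holds for $V_k$. This proves (b). Its constant comes from Corollary \ref{variation} and does not depend on $k$.

Now suppose that (a) and (b) hold up to level $k<k_*$. The unitarity defects at level $k+1$ are at most $K^C\theta_k^2\le g_k^{3/2}$, by Lemmas \ref{axial} and \ref{linear}. Since $R$ commutes with gauge transformations, Theorem \ref{exchthm} gives
\[
D_{k+1}=R(B_k+D_k)-RB_k+O_{p_{k+1}}(K^C\theta_k^2).
\]
In the gauge of Lemma \ref{axial} for $B_k$, both $B_k$ and $B_k+D_k$ are contraction fields within $2\theta_k$ of $1$. By Lemma \ref{linear},
\[
D_{k+1}(e)=\avg\sum_{e'\in\pi}\sk D_k(e')+O_{p_{k+1}}(K^C\theta_k^2).
\]
In three dimensions each path $\pi$ consists of at most seven straight pieces. Corollary \ref{line} therefore gives
\[
\|D_{k+1}\|_{p_{k+1}}\le Cp_kK^{1/2}g_k^{3/2}+K^Cg_k^{1.8}\le K^{3/4}g_k^{3/2}=g_{k+1}^{3/2}.
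\]
This is (a) at level $k+1$, and the induction is complete.

The norm of $B_k(\Box)-1$ is at most the sum of the norms of one plaquette defect and two unitarity defects. So the theorem holds for $p\le p_k$. If $p>p_k$, then $g_k\ge\exp(-p^{1/\nu}/2)$, and the theorem follows from the trivial bound $2$. \qed

\section{Proof of Corollary \ref{limit}}

We have $k_*\to\infty$ as $\beta\to\infty$. For fixed $j\ge1$, the numbers $u_{k_*-j}$ and the integers $K_{k_*-j}$ are bounded uniformly in $\beta$. The same is true of $u_{k_*}$. Also $|\ee\tr B_k(l)|\le1$. A diagonal argument gives a subsequence along which all the limits exist and each $K_{k_*-j}$ is eventually constant. The limits $\ell_j$ are positive, and $\ell_{j+1}\le\ell_j/3$.

The identity $B_{k+1}=RB_k$ expresses $\tr B_{k+1}(l)$ as a finite linear combination of traces of $B_k$ along closed paths. The coefficients depend only on $l$ and $K_k$, so the identity passes to the limit.

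Finally, a closed path $l$ can be reduced to the empty path by at most $C|l|^2$ plaquette moves and backtrack erasures. By (a) and (b), each of them changes $B_k(l)$ by at most $Cg_k$ in $\|\cdot\|_2$. \qed

\section{Proof of Corollary \ref{tension}}

Let $k=k_*$ and $L=L_k$. We define a contraction field $X$ on the square lattice $L\zz^2\times\{0\}$. An edge in direction $1$ lies in a plane $x_2=\text{const}$, and we give it the tapered planar block field of that plane. An edge in direction $2$ lies in a plane $x_1=\text{const}$, and we give it the tapered planar block field of that plane.

By Theorem \ref{exchthm}, $\|H_k-1\|_2\le\sum_{j<k}K_j^C\theta_j\le g_k^{0.8}$. Combine this with (a), \eqref{vbar} and Lemma \ref{taper}, using the first or the second axis as the vertical one. The result is $\|X-B_k\|_2\le Cg_k^{0.8}$. Let $\phi(m,n)$ be the expected normalized trace of $X$ around a rectangle of size $mL\times nL$. Since $u_*$ is large, $|\phi(1,1)|\ge1/2$.

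We now double the rectangle, as in \cite{seiler}. Place it with one side in the plane $x_1=0$. The product along this side is a contraction that depends only on that plane. Because of the tapering, the product along the other three sides depends only on the half space $x_1\ge0$. The Cauchy--Schwarz inequality for the form in \eqref{rp} gives $|\phi(m,n)|^2\le\phi(2m,n)$. The same holds in the second direction. Hence
\begin{equation}\label{lower}
\phi(2^n,2^n)\ge2^{-4^n}\qquad(n\ge1).
\end{equation}

Each $X(e)$ is a linear combination of products of $U$ along paths from $y$ to $y'$. The lengths of these paths and the sum of the absolute values of the coefficients are bounded by a number $b$ that depends only on $\beta$. So $\phi(2^n,2^n)$ is a linear combination of the numbers $\ee W_l/N$. The loops have length at most $2^{n+2}b$, and the total absolute coefficient is at most $b^{2^{n+2}}$. The combination does not depend on $N$, so \eqref{lower} also holds when $\ee W_l/N$ is replaced by a limit $f(l)$.

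Each path in $X(e)$ lies in a plane that contains $e$ and the third axis direction. Hence the projection of each loop $l$ to the first two coordinates is, as a $1$-chain, the boundary of a square of side $2^nL$. Projecting a spanning $2$-chain shows that $\area(l)\ge4^nL^2$. We may assume that $\sigma>0$ and $c\ge1$. The hypothesis and \eqref{lower} then give
\[
2^{-4^n}\le(bc^b)^{2^{n+2}}\exp(-\sigma4^nL^2).
\]
Letting $n\to\infty$, we obtain $\sigma\le L^{-2}\log2$. By \eqref{top}, this is at most $e^{4u_*}\beta^{-2}$. \qed

\begin{thebibliography}{99}
\bibitem{balaban1} T. Ba\l aban, Averaging operations for lattice gauge theories, \emph{Comm. Math. Phys.} 98 (1985), 17--51.
\bibitem{balaban2} T. Ba\l aban, Ultraviolet stability of three-dimensional lattice pure gauge field theories, \emph{Comm. Math. Phys.} 102 (1985), 255--275.
\bibitem{bs} C. Borgs and E. Seiler, Lattice Yang--Mills theory at nonzero temperature and the confinement problem, \emph{Comm. Math. Phys.} 91 (1983), 329--380.
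\bibitem{bt} B. Bringoltz and M. Teper, A precise calculation of the fundamental string tension in $SU(N)$ gauge theories in $2+1$ dimensions, arXiv:hep-th/0611286.
\bibitem{cc} S. Cao and S. Chatterjee, A state space for 3D Euclidean Yang--Mills theories, arXiv:2111.12813.
\bibitem{cns} S. Cao, R. Nissim and S. Sheffield, Dynamical approach to area law for lattice Yang--Mills, arXiv:2509.04688.
\bibitem{cchs} A. Chandra, I. Chevyrev, M. Hairer and H. Shen, Stochastic quantisation of Yang--Mills--Higgs in 3D, \emph{Invent. Math.} 237 (2024), 541--696.
\bibitem{chatterjee} S. Chatterjee, Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit, \emph{Comm. Math. Phys.} 366 (2019), 203--268.
\bibitem{survey} S. Chatterjee, Yang--Mills for probabilists, arXiv:1803.01950.
\bibitem{cj} S. Chatterjee and J. Jafarov, The $1/N$ expansion for $SO(N)$ lattice gauge theory at strong coupling, arXiv:1604.04777.
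\bibitem{cqs} I. Chevyrev, Y. Qu and H. Shen, Scaling limit of the 3D abelian Yang--Mills Langevin dynamics, arXiv:2608.27828.
\bibitem{federbush} P. Federbush, A phase cell approach to Yang--Mills theory III, \emph{Comm. Math. Phys.} 110 (1987), 293--309.
\bibitem{fss} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976), 79--95.
\bibitem{gross} L. Gross, Convergence of $U(1)_3$ lattice gauge theory to its continuum limit, \emph{Comm. Math. Phys.} 92 (1983), 137--162.
\bibitem{gubinelli} M. Gubinelli, Controlling rough paths, \emph{J. Funct. Anal.} 216 (2004), 86--140.
\bibitem{thooft} G. 't Hooft, A planar diagram theory for strong interactions, \emph{Nuclear Phys. B} 72 (1974), 461--473.
\bibitem{jafarov} J. Jafarov, Wilson loop expectations in $SU(N)$ lattice gauge theory, arXiv:1610.03821.
\bibitem{kkn} D. Karabali, C. Kim and V. P. Nair, On the vacuum wavefunction and string tension of Yang--Mills theories in $(2+1)$ dimensions, \emph{Phys. Lett. B} 434 (1998), 103--109.
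\bibitem{le} K. L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{lemoine} T. Lemoine, The heat-kernel master field on $\zz^d$ at strong coupling, arXiv:2606.28945.
\bibitem{levy} T. L\'evy, The master field on the plane, \emph{Ast\'erisque} 388 (2017).
\bibitem{lz} T. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988), 249--271.
\bibitem{npss} A. Naor, Y. Peres, O. Schramm and S. Sheffield, Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces, \emph{Duke Math. J.} 134 (2006), 165--197.
\bibitem{os} K. Osterwalder and E. Seiler, Gauge field theories on a lattice, \emph{Ann. Physics} 110 (1978), 440--471.
\bibitem{pearcy} C. Pearcy, An elementary proof of the power inequality for the numerical radius, \emph{Michigan Math. J.} 13 (1966), 289--291.
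\bibitem{px} G. Pisier and Q. Xu, Non-commutative $L^p$-spaces, in \emph{Handbook of the Geometry of Banach Spaces}, Vol. 2, North-Holland, 2003, 1459--1517.
\bibitem{seiler} E. Seiler, Upper bound on the color-confining potential, \emph{Phys. Rev. D} 18 (1978), 482--483.
\bibitem{szz} H. Shen, R. Zhu and X. Zhu, A stochastic analysis approach to lattice Yang--Mills at strong coupling, \emph{Comm. Math. Phys.} 400 (2023), 805--851.
\bibitem{sbt} D. Sutter, M. Berta and M. Tomamichel, Multivariate trace inequalities, \emph{Comm. Math. Phys.} 352 (2017), 37--58.
\bibitem{wilson} K. G. Wilson, Confinement of quarks, \emph{Phys. Rev. D} 10 (1974), 2445--2459.
\end{thebibliography}
\end{document}
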